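\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\UU}{\mathcal U}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\srk}{srk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\begin{document}

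\title[Invariant forms on geodesic simplices]{Boundedness of invariant forms on geodesic simplices in symmetric spaces of noncompact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every invariant differential form on a symmetric space of noncompact type has uniformly bounded integrals over geodesic simplices, even in absolute value. This confirms a conjecture of Dupont from 1979, and shows that every real continuous cohomology class of a connected semisimple Lie group with finite center is bounded. We also prove that geodesic $d$-simplices have uniformly bounded volume if and only if $d$ exceeds the splitting rank. As applications, we obtain lower bounds for simplicial volume from all invariant forms, and positivity of the Gromov norm on closed locally symmetric manifolds in all degrees above the splitting rank.
\end{abstract}

\maketitle

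\section{Introduction}

The simplicial volume $\|M\|$ of a closed oriented manifold $M$ is the $\ell^1$-seminorm of its real fundamental class \cite{Gro}. A lower bound for it requires a bounded cocycle. In nonpositive curvature the natural candidate is the integral of a closed form over geodesic simplices, and this candidate works when the curvature is negative \cite{Gro,IY}. Gromov conjectured that $\|M\|>0$ whenever the sectional curvature is nonpositive and the Ricci curvature is negative. He also asked whether $\chi(M)\neq0$ implies $\|M\|>0$ for aspherical $M$. Kim and Wan \cite{KW} address both problems for nonpositively curved four-manifolds by studying the integral of the Gauss--Bonnet form over geodesic simplices. For related results, see \cite{CW,BFR,Tam}.

In the presence of flats, geodesic simplices are hard to control even in the model spaces. Let $G$ be a connected semisimple Lie group with finite center, let $X=G/K$ be its symmetric space, and let $o$ be the base point. A $G$-invariant $d$-form $\omega$ on $X$ defines the continuous cocycle
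\begin{equation}\label{cocycle}
c_\omega(g_0,\dots,g_d)=\int_{\sigma(g_0o,\dots,g_do)}\omega,
\end{equation}
where $\sigma(p_0,\dots,p_d)$ is the geodesic simplex with the given ordered vertices. The map $\omega\mapsto[c_\omega]$ is van Est's isomorphism from the invariant forms onto the continuous cohomology $H^*_c(G;\R)$; see \cite{Du76}. Dupont \cite{Du79} proved that $c_\omega$ is bounded in degree two, and raised the following problem.

\begin{con}[Dupont]\label{con}
For every $G$-invariant form $\omega$ on $X$, the cocycle $c_\omega$ is bounded.
\end{con}

A weaker form of the conjecture asks only that the class of $c_\omega$ have some bounded representative. This is the surjectivity half of Monod's Problem A \cite{Mo06}.

Conjecture \ref{con} holds in rank one by \cite{IY}. In higher rank, progress has concerned the weaker form, and has come from replacing $c_\omega$ by other cocycles. Gromov \cite{Gro} treated the primary characteristic classes of flat bundles; see also \cite{Bu07b}. Hartnick and Ott \cite{HO} deduced the weaker form for a family of groups that includes the Hermitian ones. The top degree is due to Lafont and Schmidt \cite{LS} and Bucher \cite{Bu07a}. Lafont and Wang \cite{LW} and Wang \cite{Wa} reached a range of high degrees by the barycenter method; see also \cite{KK}. For Borel classes of the general linear group, see Goncharov \cite{Gon} and Bucher, Burger and Iozzi \cite{BBI}.

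Our main theorem proves Conjecture \ref{con} in its original form, and does not rely on any cancellation in the integral.

\begin{thm}\label{main}
Let $X=G/K$ be a symmetric space of noncompact type, and let $\omega$ be a $G$-invariant $d$-form on $X$. There is a constant $C(\omega)$ such that
\[
\int_{\Delta^d}|\sigma^*\omega|\le C(\omega)
\]
for every geodesic $d$-simplex $\sigma$ in $X$.
\end{thm}

\begin{cor}\label{cor-onto}
For every connected semisimple Lie group $G$ with finite center, the comparison map $H^*_{cb}(G;\R)\to H^*_c(G;\R)$ is surjective in all degrees. For an arbitrary connected Lie group $G$ with amenable radical $R$, the image of the comparison map consists exactly of the classes pulled back from $G/R$.
\end{cor}

As an application, every invariant form satisfies a Milnor--Wood inequality, and hence gives a lower bound for simplicial volume.

\begin{cor}\label{cor-MW}
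Let $\omega$ be as in Theorem \ref{main}. For every closed oriented $d$-manifold $M$ and every homomorphism $\varphi\colon\pi_1(M)\to G$,
\[
|\langle\varphi^*[c_\omega],[M]\rangle|\le C(\omega)\,\|M\|.
\]
In particular, $\|M\|>0$ if the left side is nonzero.
\end{cor}

The same method determines when the volume of geodesic simplices is bounded. The \emph{splitting rank} $\srk(X)$ is the largest dimension of a totally geodesic submanifold of $X$ that splits as $\R\times Y$. It is smaller than $\dim X$. The inequality $d>\srk(X)$ says precisely that the $d$-Ricci curvature of $X$, in the sense of \cite{CW}, is negative.

\begin{thm}\label{main-vol}
Let $X$ be a symmetric space of noncompact type and $1\le d\le\dim X$. The volumes of the geodesic $d$-simplices in $X$, counted with multiplicity, are uniformly bounded if and only if $d>\srk(X)$.
\end{thm}

\begin{cor}\label{cor-norm}
Let $M$ be a closed manifold covered by $X$, and let $d>\srk(X)$. Then every class in $H^d(M;\R)$ is bounded, and every nonzero class in $H_d(M;\R)$ has positive $\ell^1$-seminorm.
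\end{cor}

The results of \cite{LW,Wa} require $d\ge\srk(X)+2$ and exclude several factors of small dimension. For $d=\dim X$, we recover the positivity of simplicial volume from \cite{LS,Bu07a} by plain geodesic straightening, with no exceptional cases.

These results concern symmetric spaces. They do not settle Gromov's two problems for general nonpositively curved metrics, since the proof uses the algebraic structure of $X$ in an essential way.

The proof has three steps. First, we embed $X$ in a cone of positive definite matrices and bound $\omega(Z_1,\dots,Z_d)$ by the commutators $[Z_1,Z_j]$. Second, we consider Schur complements of positive linear combinations of fixed matrices, which we call networks. On a network, commutators of tangent vectors are controlled by the Hessian of the logarithm of a polynomial with nonnegative coefficients, and this gives exponential decay. Third, we show that every geodesic simplex lies in a network of bounded size. O-minimality then bounds the multiplicities that occur.

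Several ingredients come from earlier work. Linear simplices of positive matrices were used for simplicial volume by Savage \cite{Sav} and Bucher \cite{Bu07a}, and for the Borel regulator by Hamida \cite{Ham} and Goncharov \cite{Gon}. Brown \cite{Br} proved that Borel forms have convergent integrals over the linear simplices associated with graphs. Parallel sums, their variational description, and the integral formula for the geometric mean are classical in the theory of electrical networks and operator means \cite{AT,KA}. The use of tame geometry to bound cocycles goes back to \cite{Gro,Bu07b}.

\section{Boundedness of integrals over geodesic simplices}

We begin by fixing notation and describing the invariant forms. We then prove the commutator estimate for networks, transfer it to geodesic simplices, and deduce the main theorems.

\subsection{Definitions of geodesic simplices and the matrix model}

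\subsubsection{Geodesic simplices}
For points $x,y$ of a Hadamard manifold, let $t\mapsto x\#_ty$, $t\in[0,1]$, be the constant speed geodesic from $x$ to $y$. The geodesic simplex with vertices $p=(p_0,\dots,p_d)$ is obtained by coning successively to $p_1,\dots,p_d$. The cone parameters identify the interior of $\Delta^d$ with $(0,1)^d$, and in these coordinates the simplex is the smooth map
\begin{equation}\label{simplex}
\sigma_p(t_1,\dots,t_d)=\bigl(\cdots((p_0\#_{t_1}p_1)\#_{t_2}p_2)\cdots\bigr)\#_{t_d}p_d .
\end{equation}
All our integrals are independent of the parametrization, so we use \eqref{simplex} throughout.

\subsubsection{Positive definite matrices}
Let
\[
\A=M_{N_1}(\C)\oplus\dots\oplus M_{N_r}(\C)\subset M_N(\C)
\]
be an algebra of block diagonal matrices. Let $\HH$ be its space of Hermitian elements, and $\PP\subset\HH$ the cone of positive definite elements. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. On $\PP$ we have the $\HH$-valued $1$-form
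\[
\theta=x^{-1/2}\,dx\,x^{-1/2},
\]
and $\|\theta\|_2^2$ is the usual nonpositively curved symmetric metric. Any $x,y\in\PP$ can be written as $x=gg^*$ and $y=g\diag(\lambda_i)g^*$ with $g\in\A$ invertible and $\lambda_i>0$. Then
\begin{equation}\label{mean}
x\#_ty=g\diag(\lambda_i^t)g^* .
\end{equation}

\subsubsection{Embedding the symmetric space}\label{embedding}
Compact factors of $G$ act trivially on $X$, so we may assume that the Lie algebra $\g=\kk\oplus\p$ has no compact ideals. The invariant forms on $X$ correspond to the $\kk$-invariant alternating forms on $\p=T_oX$. The splitting rank is
\[
\srk(X)=\max_{0\ne H\in\p}\dim\{Y\in\p:[H,Y]=0\}.
\]
It is less than $\dim X$, since $\p$ generates $\g$ and $\g$ has no center.

Let $\rho=\rho_1\oplus\dots\oplus\rho_r$ be a faithful finite-dimensional complex representation of $\g$. Choose inner products for which $\rho_i(\kk)$ is skew-Hermitian and $\rho_i(\p)$ is Hermitian. Then $\rho$ takes values in an algebra $\A$ as above. We integrate $\rho$ to the universal cover of $G$ and define
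\[
\jmath\colon X\to\PP,\qquad \jmath(go)=\rho(g)\rho(g)^* .
\]
This map sends the geodesic $g\exp(tY)o$, $Y\in\p$, to the geodesic $\rho(g)e^{2t\rho(Y)}\rho(g)^*$. Hence it sends geodesic simplices to geodesic simplices.

Every point of $X$ is $go$ for some $g\in\exp\p$, and then $\jmath(go)^{1/2}=\rho(g)$. For such $g$,
\begin{equation}\label{frame}
(\jmath^*\theta)(g_*Y)=2\rho(Y)\qquad(Y\in\p).
\end{equation}
In particular, $\|\jmath^*\theta\|_2$ is uniformly comparable to the Riemannian norm of $X$.

\subsection{Invariant forms and commutators}

\begin{defn}
A complex-valued alternating $d$-form $\alpha$ on the real vector space $\HH$, with $d\ge2$, is a \emph{commutator form} if there is a constant $C$ such that
\begin{equation}\label{commform}
|\alpha(Z_1,\dots,Z_d)|\le C\max_j\|[Z_1,Z_j]\|
\end{equation}
whenever $\|Z_1\|,\dots,\|Z_d\|\le1$.
\end{defn}

Since $\alpha$ is alternating, \eqref{commform} also holds with any other $Z_i$ in the role of $Z_1$.

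\begin{lem}\label{examples}
Linear combinations of commutator forms of the same degree, and wedge products of commutator forms, are commutator forms. So are the following:
\begin{itemize}
\item[(i)] $(Z_1,Z_2)\mapsto\phi([Z_1,Z_2])$, for any linear functional $\phi$ on $\A$;
\item[(ii)] for $k\ge2$ and with $\tr_i$ the trace of the $i$-th block,
\[
\beta_{i,k}(Z_1,\dots,Z_{2k-1})=\sum_{\pi\in S_{2k-1}}\sgn(\pi)\tr_i(Z_{\pi(1)}\cdots Z_{\pi(2k-1)}).
\]
\end{itemize}
\end{lem}

\begin{proof}
The claims about linear combinations and (i) are clear. In each term of a wedge product, apply \eqref{commform} to the factor that contains $Z_1$.

For (ii), a cycle of length $2k-1$ is even. Hence $\beta_{i,k}=(2k-1)S$, where
\[
S=\sum_\pi\sgn(\pi)\tr_i(Z_1Z_{\pi(2)}\cdots Z_{\pi(2k-1)})
\]
and $\pi$ now runs over the permutations of $\{2,\dots,2k-1\}$. Moving $Z_{\pi(2)}$ to the end is an odd permutation of these $2k-2$ factors. By cyclicity of the trace,
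\[
S=-\sum_\pi\sgn(\pi)\tr_i(Z_{\pi(2)}Z_1Z_{\pi(3)}\cdots Z_{\pi(2k-1)}).
\]
Adding the two expressions gives
\[
2S=\sum_\pi\sgn(\pi)\tr_i\bigl([Z_1,Z_{\pi(2)}]Z_{\pi(3)}\cdots Z_{\pi(2k-1)}\bigr),
\]
which implies \eqref{commform}.
\end{proof}

We use the classical description of the cohomology of compact symmetric spaces, due to Cartan, Koszul and Borel. See \cite[Chapters X and XI]{GHV}, where it is expressed by saying that a symmetric pair is a Cartan pair whose Samelson space is $P^-$.

\begin{thm}\label{cartan}
Let $U$ be a compact simply connected Lie group with an involution $\tau$, and let $\pi\colon U\to U/U^\tau$ be the projection. Write $H^*(U;\C)=\Lambda P$, where $P$ is the space of primitive classes, and let $P^-\subset P$ be the $(-1)$-eigenspace of $\tau^*$. Then the image of
\[
\pi^*\colon H^*(U/U^\tau;\C)\to H^*(U;\C)
\]
is $\Lambda P^-$. Its kernel is the ideal generated by the positive degree characteristic classes of the principal bundle $\pi$.
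\end{thm}

The space $P$ is spanned by the classes of the bi-invariant forms
\begin{equation}\label{primitive}
(Y_1,\dots,Y_{2k-1})\mapsto\sum_{\varsigma\in S_{2k-1}}\sgn(\varsigma)\tr\bigl(\rho'(Y_{\varsigma(1)})\cdots\rho'(Y_{\varsigma(2k-1)})\bigr),
\end{equation}
where $k\ge2$ and $\rho'$ is a finite-dimensional representation. Indeed, the polynomials $\tr\rho'(Y)^k$ span the invariant polynomials \cite[\S23.1]{Hu}, and they vanish for $k=1$ by semisimplicity. The Cartan transgression maps the invariant polynomials onto $P$, and it sends $\tr\rho'(Y)^k$ to a multiple of \eqref{primitive}; see \cite[Chapter VI]{GHV}.

\begin{prop}\label{extension}
The faithful representation $\rho$ can be chosen so that, for every invariant form $\omega$ of positive degree on $X$, there is a commutator form $\alpha$ on $\HH$ with
\[
\omega=\jmath^*\bigl(\alpha(\theta,\dots,\theta)\bigr).
\]
Here $\alpha(\theta,\dots,\theta)$ is the form obtained by applying $\theta$ to each argument of $\alpha$.
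\end{prop}

\begin{proof}
Let $U$ be the simply connected group with Lie algebra $\kk\oplus i\p$, and let $\tau$ be the Cartan involution. The group $U^\tau$ is connected. Complex multilinear extension identifies the algebra of complex-valued $\kk$-invariant forms on $\p$ with the algebra of invariant forms on $U/U^\tau$. The latter is $H^*(U/U^\tau;\C)$.

Consider the map
\[
f\colon U/U^\tau\to U,\qquad f(uU^\tau)=u\tau(u)^{-1}.
\]
If $\beta$ is a bi-invariant form on $U$, then $f^*\beta$ is invariant, and its value at the origin is $2^{\deg\beta}\beta|_{i\p}$. If $[\beta]$ is primitive, then $\pi^*f^*[\beta]=[\beta]-\tau^*[\beta]$. Thus $\pi^*f^*P=P^-$. By Theorem \ref{cartan} and induction on the degree, $H^*(U/U^\tau;\C)$ is generated by $f^*P$ and the characteristic classes.

The curvature of the canonical connection at the origin is, up to sign, $(Y_1,Y_2)\mapsto[Y_1,Y_2]$. So the characteristic forms are polynomials in the components of the bracket. The space $f^*P$ is spanned by the restrictions of the forms \eqref{primitive} for finitely many representations. Let $\rho_1,\dots,\rho_r$ be these representations together with the adjoint representation.

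We have shown that $\omega_o$ is a polynomial without constant term in the components of $[Y_1,Y_2]$ and the forms $\rho^*\beta_{i,k}$. Since $\rho$ is faithful, each component of $[Y_1,Y_2]$ equals $\phi([\rho Y_1,\rho Y_2])$ for some linear functional $\phi$ on $\A$. By Lemma \ref{examples}, there is a commutator form $\alpha$ with $\omega_o=(2\rho)^*\alpha$. The result follows from \eqref{frame} and the invariance of $\omega$.
\end{proof}

\subsection{A commutator estimate for networks}

\begin{defn}
Let $F$ be a finite-dimensional Hermitian space. Let $A_1,\dots,A_m$ be positive semidefinite operators on $\C^N\oplus F$ whose sum is positive definite, and put
\[
A(s)=\sum_{a=1}^me^{s_a}A_a\qquad(s\in\R^m).
\]
Define a positive definite $N\times N$ matrix $\Sigma(s)$ by
\begin{equation}\label{network}
\langle\Sigma(s)v,v\rangle=\min_{z\in F}\bigl\langle A(s)(v,z),(v,z)\bigr\rangle .
\end{equation}
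We call the map $\Sigma$ a \emph{network} of \emph{size} $(N,m,\dim F)$.
\end{defn}

Thus $\Sigma(s)$ is a Schur complement of $A(s)$. Let $A_F$ be the compression of $A$ to $F$, and set
\[
D(s)=\det A(s)\,\det A_F(s),\qquad h_s(w)=\partial_w^2\log D(s)\quad(w\in\R^m).
\]
In this subsection we abbreviate $\theta(w)=\Sigma^{-1/2}(\partial_w\Sigma)\Sigma^{-1/2}$ and $|w|_1=\sum_a|w_a|$.

\begin{lem}\label{hessian}
At every $s\in\R^m$, and for all $w,w'\in\R^m$,
\[
\|\theta(w)\|\le|w|_1,\qquad \|[\theta(w),\theta(w')]\|\le4\sqrt{h_s(w)}\;|w'|_1 .
\]
\end{lem}

\begin{proof}
Put
\[
q_a=e^{s_a}A^{-1/2}A_aA^{-1/2},\qquad Q=\sum_aw_aq_a .
\]
Then $q_a\ge0$ and $\sum_aq_a=1$. Let $\Pi$ be the orthogonal projection onto $A^{1/2}F$.

Let $Ev=(v,z(v))$ be the minimizer in \eqref{network}. It is characterized by $AEv\perp F$, and $\Sigma=E^*AE$. Since $\partial_wE$ takes values in $F$, we have $\partial_w\Sigma=E^*(\partial_wA)E$. The map $V=A^{1/2}E\Sigma^{-1/2}$ is an isometry onto $(A^{1/2}F)^\perp$. Hence
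\begin{equation}\label{compression}
\theta(w)=V^*QV,\qquad VV^*=1-\Pi .
\end{equation}
This proves the first inequality.

For the second, consider the positive semidefinite operator
\[
T=\sum_aw_a^2q_a-Q^2=\sum_a(w_a-Q)q_a(w_a-Q).
\]
Differentiating the two determinants twice gives $h_s(w)=h'+h''$, where
\begin{align*}
h'&=\partial_w^2\log\det A=\tr T=\sum_a\|q_a^{1/2}(w_a-Q)\|_2^2,\\
h''&=\partial_w^2\log\det A_F=\tr\Bigl(\Pi\sum_aw_a^2q_a\Bigr)-\tr(\Pi Q\Pi Q)\\
&=\tr(\Pi T)+\|(1-\Pi)Q\Pi\|_2^2 .
\end{align*}
Since $[Q,q_a]=[Q-w_a,q_a]$ and $\|q_a\|\le1$, the first formula gives $\|[Q,q_a]\|\le2\sqrt{h'}$. The second gives $\|V^*Q\Pi\|\le\sqrt{h''}$. By \eqref{compression},
\[
[V^*QV,V^*q_aV]=V^*\bigl([Q,q_a]-Q\Pi q_a+q_a\Pi Q\bigr)V .
\]
The norm of this operator is at most $2\sqrt{h'}+2\sqrt{h''}\le4\sqrt{h_s(w)}$. Multiply by $w'_a$ and sum over $a$.
\end{proof}

The next lemma turns this estimate into exponential decay in adapted coordinates.

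\begin{lem}\label{normal}
For each size there are a constant $C$ and a finite set $\LL$ of linear forms on $\R^m$ with the following property. Every network of that size has a family $\UU$ of at most $C$ affine functions on $\R^m$, with linear parts in $\LL$, such that at each $s\in\R^m$ we can write
\[
\theta=\sum_{i=1}^mZ_i\ell_i,\qquad\|Z_i\|\le C,\qquad\|[Z_i,Z_j]\|\le C\min(\eps_i,\eps_j).
\]
Here $\ell_1,\dots,\ell_m$ is a basis of $(\R^m)^*$, the $Z_i$ are values of $\theta$, and for each $i$ either $\eps_i=0$ or
\[
\ell_i=du_i\quad\text{and}\quad\eps_i=e^{-|u_i(s)|/2}\quad\text{for some }u_i\in\UU .
\]
\end{lem}

\begin{proof}
Write each $A_a$ as a sum of positive semidefinite operators of rank one, and apply the Cauchy--Binet formula to both determinants. This gives
\[
D(s)=\sum_\nu c_\nu e^{\langle\nu,s\rangle},\qquad c_\nu>0,
\]
where $\nu$ runs over some set of vectors in $\mathbb Z_{\ge0}^m$ with $|\nu|_1=N+2\dim F$. The numbers $\mu_\nu=c_\nu e^{\langle\nu,s\rangle}/D(s)$ form a probability distribution, and $h_s(w)$ is the variance of $\langle\nu,w\rangle$. Thus
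\[
h_s(w)=\sum_{\{\nu,\nu'\}}\mu_\nu\mu_{\nu'}\langle\nu-\nu',w\rangle^2 .
\]
For each unordered pair of distinct exponents, choose an order and put $u=\log(\mu_\nu/\mu_{\nu'})$. This is an affine function of $s$ with linear part $\nu-\nu'$. Let $\UU$ be the family of these functions. Its cardinality is bounded, and its linear parts lie in a finite set $\LL$, both depending only on the size. Since $\mu_\nu,\mu_{\nu'}\le1$, we have $\mu_\nu\mu_{\nu'}\le e^{-|u|}$. Therefore
\begin{equation}\label{variance}
h_s(w)\le\sum_{u\in\UU}e^{-|u(s)|}\,du(w)^2 .
\end{equation}

Fix $s$, and list $\UU$ in order of nondecreasing $|u(s)|$. Going through the list, keep a function if its differential is independent of the differentials already kept. Let $u_1,\dots,u_b$ be the functions kept. Put $\ell_i=du_i$ and $\eps_i=e^{-|u_i(s)|/2}$ for $i\le b$. Complete these forms to a basis using coordinate forms, and put $\eps_i=0$ for $i>b$. Only finitely many bases can arise in this way. So the dual basis $w_1,\dots,w_m$ satisfies $|w_i|_1\le C$.

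Let $i\le b$. If $u$ precedes $u_i$ in the list, then $du$ is a combination of $\ell_1,\dots,\ell_{i-1}$, so $du(w_i)=0$. Every other $u$ has $|u(s)|\ge|u_i(s)|$. If $i>b$, then $du(w_i)=0$ for all $u\in\UU$. In both cases \eqref{variance} gives $h_s(w_i)\le C\eps_i^2$. Set $Z_i=\theta(w_i)$ and apply Lemma \ref{hessian} to $(w_i,w_j)$ and to $(w_j,w_i)$.
\end{proof}

\subsection{Geodesic simplices lie in networks}

The \emph{parallel sum} of positive definite matrices is $x:y=(x^{-1}+y^{-1})^{-1}$. It commutes with congruences $x\mapsto gxg^*$, and it satisfies
\begin{equation}\label{parallel}
\langle(x:y)v,v\rangle=\min_{v'}\bigl(\langle xv',v'\rangle+\langle y(v-v'),v-v'\rangle\bigr).
\end{equation}
Both facts are checked by diagonalizing $x$ and $y$ simultaneously.

\begin{lem}\label{quadrature}
For $x,y\in\PP$ and $0<t<1$, there are positive numbers $a_j,b_j$ with
\[
x\#_ty=\sum_{j=1}^N(a_jx):(b_jy).
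\]
\end{lem}

\begin{proof}
Use the notation of \eqref{mean}, and let $\lambda_1,\dots,\lambda_k$ be the distinct values among the $\lambda_i$. For $r>0$, put
\[
f(r)=\Bigl(\frac{\lambda_i}{\lambda_i+r}\Bigr)_{i\le k}\in\R^k .
\]
The beta integral gives
\[
(\lambda_i^t)_{i\le k}=\frac{\sin\pi t}{\pi}\int_0^\infty f(r)\,r^{t-1}\,dr .
\]
We claim that this vector lies in the convex cone generated by the $f(r)$. Otherwise, some nonzero linear functional $\phi$ is nonnegative on every $f(r)$ and nonpositive on the integral. But $\phi\circ f$ is a nonzero rational function, because the poles $-\lambda_i$ are distinct. Its integral is then positive, a contradiction.

By Carath\'eodory's theorem, the vector is a positive combination of at most $k\le N$ of the $f(r)$. After splitting a term if necessary, we obtain $a_j,r_j>0$ such that
\[
\lambda_i^t=\sum_{j=1}^Na_j\frac{\lambda_i}{\lambda_i+r_j}\qquad\text{for all }i.
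\]
With $b_j=a_j/r_j$, the $j$-th term is $a_j:(b_j\lambda_i)$. Apply the congruence by $g$.
\end{proof}

\begin{lem}\label{contain}
Fix $\A$ and $d$. For every $p\in\PP^{d+1}$, there is a network $\Sigma_p\colon\R^m\to\PP$ whose image contains $\sigma_p((0,1)^d)$. Its size depends only on $N$ and $d$, and $\Sigma_p(s)$ is a fixed rational function of the entries of $p$ and the numbers $e^{s_a}$.
\end{lem}

\begin{proof}
Let $\Sigma'$ and $\Sigma''$ be networks in disjoint sets of variables, defined by the Hermitian forms $A'$ and $A''$. Then $\Sigma'+\Sigma''$ is the network defined by
\[
A'[(v,z')]+A''[(v,z'')],
\]
where we minimize over $z',z''$. By \eqref{parallel}, $\Sigma':\Sigma''$ is the network defined by
\[
A'[(v',z')]+A''[(v-v',z'')],
\]
where we minimize over $v',z',z''$. Both forms are positive definite, and the new sizes depend only on the old ones.

Define $\Sigma^0(s)=e^sp_0$ and, inductively,
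\[
\Sigma^k=\sum_{j=1}^N\Sigma^{k-1}(s^{(j)}):(e^{r_j}p_k),
\]
where $s^{(1)},\dots,s^{(N)},r_1,\dots,r_N$ are independent variables. These are networks with values in $\PP$. The image of a network is invariant under multiplication by positive scalars, as one sees by adding a constant to all the variables. By Lemma \ref{quadrature} and induction, the image of $\Sigma^k$ contains $\sigma_{(p_0,\dots,p_k)}((0,1)^k)$. Take $\Sigma_p=\Sigma^d$.
\end{proof}

We now use Wilkie's theorem that the real field with the exponential function is o-minimal \cite{Wi}. Sets and maps definable in this structure have the following standard properties \cite[Chapters 3, 6 and 7]{vdD}.
\begin{itemize}
\item[(D1)] A definable surjection has a definable section.
\item[(D2)] A definable map on $(0,1)^d$ is $C^1$ on an open subset of full measure.
\item[(D3)] In a definable family of sets, the number of connected components is uniformly bounded.
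\end{itemize}

For linear forms $\ell_1,\dots,\ell_m$ on $\R^d$, numbers $\eps_i\ge0$, and a set $I=\{i_1<\dots<i_d\}$, we write
\[
\ell_I=\det(\ell_{i_1},\dots,\ell_{i_d}),\qquad\eps_I=\eps_{i_1}\cdots\eps_{i_d}.
\]

\begin{prop}\label{key}
Fix $\A$ and $d\ge1$. There are constants $m$ and $C$ with the following property. For every $p\in\PP^{d+1}$, there is a function $\Psi\ge0$ on $(0,1)^d$ with $\int\Psi\le C$ such that, at almost every $t$,
\[
(\sigma_p^*\theta)_t=\sum_{i=1}^mZ_i\ell_i
\]
for some $Z_i\in\HH$ and linear forms $\ell_i$ on $\R^d$. Moreover, there are numbers $\eps_i\in[0,1]$ such that
\begin{gather}
\|Z_i\|\le C,\qquad\|[Z_i,Z_j]\|\le C\min(\eps_i,\eps_j),\label{key1}\\
\sum_{|I|=d}\eps_I^{1/(2d)}\,|\ell_I|\le\Psi(t).\label{key2}
\end{gather}
\end{prop}

\begin{proof}
The map $(x,y,t)\mapsto x\#_ty$ is definable. Indeed, \eqref{mean} describes its graph by a formula with existential quantifiers over $g$ and the numbers $\log\lambda_i$. Hence
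\[
\{(p,t,s)\in\PP^{d+1}\times(0,1)^d\times\R^m:\Sigma_p(s)=\sigma_p(t)\}
\]
is definable. By Lemma \ref{contain}, it projects onto $\PP^{d+1}\times(0,1)^d$. By (D1), there is a definable map $(p,t)\mapsto s_p(t)$ with
\[
\sigma_p=\Sigma_p\circ s_p .
\]
By (D2), each $s_p$ is $C^1$ on an open set $O_p$ of full measure.

Let $\UU$ and $\LL$ be given by Lemma \ref{normal} for the network $\Sigma_p$. Recall that $\LL$ does not depend on $p$. For $t\in O_p$, pull back the decomposition in that lemma by $(ds_p)_t$. The matrices $Z_i$ lie in $\HH$ because $\Sigma_p$ takes values in $\PP$. Then \eqref{key1} holds, and \eqref{key2} holds with
\[
\Psi(t)=\sum_{\mathbf u\in\UU^d}\exp\Bigl(-\frac{|\mathbf u(s_p(t))|_1}{4d}\Bigr)\,\bigl|\det d(\mathbf u\circ s_p)_t\bigr| .
\]
Here $\mathbf u=(u_1,\dots,u_d)$ is regarded as an affine map $\R^m\to\R^d$.

It remains to bound $\int\Psi$. For each $L\in\LL^d$, the sets
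\[
\{t\in(0,1)^d:L(s_p(t))=y\},\qquad p\in\PP^{d+1},\ y\in\R^d,
\]
form a definable family. By (D3), they have at most $B$ connected components, with $B$ independent of $p$, $y$ and $L$. Each map $\mathbf u\circ s_p$ differs from some $L\circ s_p$ by a constant. A point of $O_p$ where its Jacobian is nonzero is isolated in its fiber, so each fiber contains at most $B$ such points. By the area formula, the integral of each term of $\Psi$ is at most
\[
B\int_{\R^d}e^{-|y|_1/(4d)}\,dy=B\,(8d)^d .
\]
The number of terms is bounded independently of $p$.
\end{proof}

\subsection{Proofs of the main theorems}

Below, $C$ and $c$ denote positive constants that do not depend on the simplex or on the point $t$. We identify a geodesic simplex in $X$ with its image $\sigma_p$ under $\jmath$.

\begin{proof}[Proof of Theorem \ref{main}]
The case $d=0$ is trivial. For $d>0$, choose $\rho$ and $\alpha$ as in Proposition \ref{extension}, and apply Proposition \ref{key}. At almost every $t$,
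\[
\sigma^*\omega=\sum_{|I|=d}\alpha(Z_{i_1},\dots,Z_{i_d})\,\ell_I\;dt_1\wedge\dots\wedge dt_d .
\]
Apply \eqref{commform} with the index $i\in I$ of smallest $\eps_i$ in the first position. By \eqref{key1}, and since all $\eps_i\le1$,
\[
|\alpha(Z_{i_1},\dots,Z_{i_d})|\le C\min_{i\in I}\eps_i\le C\eps_I^{1/(2d)} .
\]
Now \eqref{key2} gives
\[
\int|\sigma^*\omega|\le C\int\Psi\le C. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-vol}]
Suppose first that $d>\srk(X)$, and fix any faithful $\rho$. A nonzero element of $\rho(\p)$ cannot commute with a $d$-dimensional subspace of $\rho(\p)$. By compactness, there is $c>0$ with the following property: for every $d$-dimensional subspace $E\subset\rho(\p)$ and every $H\in E$ with $\|H\|_2=1$,
\begin{equation}\label{gap}
\max\{\|[H,Y]\|:Y\in E,\ \|Y\|_2=1\}\ge c .
\end{equation}

Fix a point $t$ at which Proposition \ref{key} applies and $d\sigma$ is injective. Write $\vartheta=(\sigma_p^*\theta)_t$. By \eqref{frame}, $E=\vartheta(\R^d)$ is a $d$-dimensional subspace of $\rho(\p)$. On $\R^d$ consider the quadratic forms
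\[
|w|^2=\|\vartheta(w)\|_2^2,\qquad |w|_*^2=\sum_i\eps_i^{1/d}\,\ell_i(w)^2 .
\]
Let $0\le\kappa_1\le\dots\le\kappa_d$ be the square roots of the eigenvalues of the second form relative to the first. We claim that
\begin{equation}\label{product}
\kappa_1\cdots\kappa_d\ge c .
\end{equation}

Let $Y=\vartheta(w')$ with $|w'|=1$. Then $\|[Z_i,Y]\|\le C$. Also, by \eqref{key1},
\[
\|[Z_i,Y]\|\le C\eps_i^{1/2}\sum_j\eps_j^{1/2}|\ell_j(w')|\le C\eps_i^{1/2}|w'|_*\le C\eps_i^{1/2}\kappa_d .
\]
Since $\min(1,x)\le x^{1/d}$ for $x\ge0$, these two bounds give
\[
\|[Z_i,Y]\|\le C\eps_i^{1/(2d)}\kappa_d^{1/d}.
\]
Hence $\|[\vartheta(w),Y]\|\le C\kappa_d^{1/d}|w|_*$ for all $w$. Choose $w$ with $|w|=1$ and $|w|_*=\kappa_1$. Then \eqref{gap} yields
\[
\kappa_1\kappa_d^{1/d}\ge c .
\]
As $\kappa_d\ge\kappa_1$, this implies $\kappa_d\ge c$, after decreasing $c$. Therefore
\[
\kappa_1\cdots\kappa_d\ge\kappa_1^{d-1}\kappa_d\ge c\,\kappa_d^{1/d}\ge c,
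\]
which proves \eqref{product}.

The Jacobian of $\sigma$ at $t$ is comparable to the volume density of $|\cdot|$. By \eqref{product}, it is at most a constant times the volume density of $|\cdot|_*$. By the Cauchy--Binet formula and \eqref{key2}, the latter density is
\[
\Bigl(\sum_{|I|=d}\eps_I^{1/d}\ell_I^2\Bigr)^{1/2}\le\Psi(t).
\]
Integrating over $t$ gives $\vol(\sigma)\le C$.

Conversely, suppose that $d\le\srk(X)$. Then $X$ contains a totally geodesic product $\R\times Y$ with $\dim Y\ge d-1$. Choose a point $y\in Y$ and a geodesic $(d-1)$-simplex $\tau$ in $\{0\}\times Y$ of positive volume; a small, nearly regular simplex will do. The cone over $\tau$ with apex $(L,y)$ is the geodesic simplex
\[
(z,t)\mapsto(tL,\ \tau(z)\#_ty).
\]
Its volume is at least $L\int_0^1\vol_{d-1}(\tau\#_ty)\,dt$. The integral is positive and independent of $L$, so these volumes are unbounded.
\end{proof}

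\begin{proof}[Proof of Corollary \ref{cor-onto}]
For semisimple $G$ with finite center, every class in $H^*_c(G;\R)$ is represented by a cocycle \eqref{cocycle}, and this cocycle is bounded by Theorem \ref{main}.

For a general connected Lie group $G$, the quotient $G/R$ is semisimple with trivial center. Since $R$ is amenable, pullback gives an isomorphism $H^*_{cb}(G/R;\R)\to H^*_{cb}(G;\R)$; see \cite{Mo01}. The second statement now follows from the first and the naturality of the comparison map.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-MW}]
The pullback of $c_\omega$ to $\pi_1(M)$ is bounded by $C(\omega)$. It defines a singular cocycle on $M$ with the same bound. Evaluate this cocycle on a real fundamental cycle and take the infimum over all such cycles.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-norm}]
Let $\eta$ be a closed $d$-form on $M$. Geodesic straightening $\operatorname{str}$ is chain homotopic to the identity \cite{Gro,IY}. So the singular cocycle $\sigma\mapsto\int_{\operatorname{str}(\sigma)}\eta$ represents $[\eta]$. By Theorem \ref{main-vol}, it is bounded by $C\|\eta\|_\infty$. Finally, a nonzero class in $H_d(M;\R)$ pairs nontrivially with some $[\eta]$, so its $\ell^1$-seminorm is positive.
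\end{proof}

\end{document}
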